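\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,indentfirst}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{Prop}{Proposition}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\fib}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title{\textbf{Lipschitz almost complex structures and the singular set of pseudoholomorphic integral cycles}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

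\textbf{Abstract}: \textit{Let $J$ be a Lipschitz almost complex structure on a sub-bundle of the tangent bundle of a manifold. We prove that the singular set of a $2p$-dimensional integral cycle with positively oriented $J$-invariant tangent planes has locally finite $(2p-2)$-dimensional upper Minkowski content, hence locally finite $\mathcal{H}^{2p-2}$-measure. In particular, for $p=1$ the singularities are isolated. The Lipschitz assumption cannot be weakened to H\"older continuity of every exponent less than one, even for Legendrian cycles in a contact $5$-manifold.}

\section{Introduction}

In a complex manifold, an integral cycle whose tangent planes are complex and positively oriented is a sum of analytic subvarieties, by a theorem of King \cite{K}. Its singular set therefore has locally finite measure in real codimension two. A non-integrable structure $J$ has in general no holomorphic functions, and even the case of two-dimensional cycles has required long proofs. Their singularities were shown to be isolated by Taubes \cite{Ta} in symplectic $4$-manifolds, by Rivi\`ere and Tian \cite{RT2} when $J$ is locally compatible with a symplectic form (see also \cite{Ch}), and by Bellettini and Rivi\`ere \cite{BR} for Special Legendrians in $S^5$. Bellettini \cite{B1} extended the last result to every contact manifold $(\M^5,\alpha)$ with a smooth $J$ on $\ker\alpha$ such that $d\alpha(v,Jv)=0$.

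Here we extend the theorem of \cite{B1} to cycles of any dimension and to Lipschitz structures.

\medskip

\textbf{Setting and main result}. Let $\M$ be a smooth manifold, $H\subset T\M$ a sub-bundle and $J$ an endomorphism of $H$ with $J^2=-Id$. We assume only that $H$ and $J$ are locally Lipschitz, and we fix a locally Lipschitz Riemannian metric $g$ for which $J$ is orthogonal. The cases to keep in mind are $H=T\M$ and $H=\ker\alpha$.

A \textbf{$J$-cycle} of dimension $2p\geq2$ is an integer multiplicity rectifiable current $T$, with locally finite mass and $\p T=0$, whose oriented tangent plane is almost everywhere of the form\footnote{So $J$-invariant planes carry their complex orientation. This agrees with \cite{B1}, where they are identified with the planes calibrated by a two-form. For currents we refer to \cite{F} and \cite{Si}.}
$$e_1\wedge Je_1\wedge\dots\wedge e_p\wedge Je_p,\qquad e_j\in H.$$
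A point of $\spt T$ is \textit{regular} if, near it, $\spt T$ is an embedded $C^1$ submanifold of dimension $2p$. By the constancy theorem, $T$ has constant multiplicity there. The other points of $\spt T$ form the closed set $\Sing T$.

We say that a set has \textbf{locally finite $d$-content} if, within any given compact set, its $r$-separated subsets have at most $Cr^{-d}$ points, with $C$ independent of $r\in(0,1)$. This is the same as local finiteness of the $d$-dimensional upper Minkowski content, and it implies local finiteness of $\mathcal{H}^d$.

\begin{thm}
\label{thm:main}
Let $H$ and $J$ be locally Lipschitz and let $T$ be a $J$-cycle of dimension $2p$. Then $\Sing T$ has locally finite $(2p-2)$-content. In particular
$$\mathcal{H}^{2p-2}(K\cap\Sing T)<\infty\quad\text{for every compact }K\subset\M,$$
and for $p=1$ the singular points are isolated. The regular part is of class $C^{1,\gamma}$ for every $\gamma<1$, and it is smooth if $H$ and $J$ are smooth.
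\end{thm}

The theorem of \cite{B1} is the case $p=1$, $\dim\M=5$, $H=\ker\alpha$, with $J$ smooth and $d\alpha(v,Jv)=0$. In section \ref{ex} we keep all of these assumptions except smoothness, and exhibit a structure $J\in\bigcap_{\gamma<1}C^{0,\gamma}$ with a $J$-cycle whose singular set has positive area.

Recall that a cycle is \textit{semi-calibrated} by a form of comass at most one if the form takes the value one on almost every tangent plane.

\begin{cor}
\label{cor:semi}
Let $\beta$ be a locally Lipschitz two-form, of comass at most one for a locally Lipschitz metric. The singular set of an integral cycle semi-calibrated by $\beta^p/p!$ has locally finite $(2p-2)$-content.
\end{cor}

The best earlier results come from the theory of semi-calibrated currents, which uses center manifolds and assumes a $C^{3,\varepsilon}$ ambient manifold and a $C^{2,\varepsilon}$ form. In that setting De Lellis, Spadaro and Spolaor \cite{DSS} proved that two-dimensional cycles have isolated singularities. For $p=1$, what is new here is therefore the regularity of the data, which is optimal on the H\"older scale. Parametrized curves in Lipschitz structures were studied in \cite{IS}.

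For semi-calibrated cycles of dimension $m>2$, Spolaor \cite{Sp} showed that the singular set has dimension at most $m-2$, and Minter, Parise, Skorobogatova and Spolaor \cite{MPSS} that it is countably $(m-2)$-rectifiable. Measure bounds are known for parts of it. Caldini and Skorobogatova \cite{CS} treat the flat singular points of locally highest density. For area minimizers, Krummel and Wickramasekera \cite{KW} split the singular set into locally compact pieces, each of finite measure near its own points. These results do not bound the measure of the whole singular set in a compact set. For $p\geq2$, theorem \ref{thm:main} is to our knowledge new even when $J$ is smooth and compatible with a symplectic form.

Rivi\`ere and Tian \cite{RT1}, \cite{RT2} conjectured that the singular set of a weakly pseudoholomorphic map has locally finite measure in codimension four. Caniato \cite{Ca} recently reduced the case of projective targets, under the closedness condition below, to a measure bound for intersections of $J$-cycles. Theorem \ref{thm:main} supplies that bound.

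\begin{cor}
\label{cor:maps}
Let $(\M^{2n},J)$ be a smooth almost complex manifold, $n\geq2$, and let $U\in W^{1,2}_{loc}(\M,\CP^N)$ satisfy $dU\circ J=i\,dU$. Assume that the pull-back of the Fubini--Study form is closed as a distribution (by \cite{Ca} this is automatic if $J$ is real analytic). Then the singular set of $U$ has locally finite $(2n-4)$-content.
\end{cor}

We will deduce theorem \ref{thm:main} from a statement on the density $\Theta_T$ of $T$. For $Q=1$ it describes the intersection of two $J$-cycles of any dimensions.

\begin{thm}
\label{thm:levels}
Let $T$ and $S$ be $J$-cycles of dimensions $2p$ and $2q$, let $Q\geq1$ be an integer and let $E=\{\Theta_T\geq Q\}$. Then $\p(S\res E)=0$. If $\|S\|(E)=0$, then $E\cap\spt S$ has locally finite $(2q-2)$-content.
\end{thm}

For integrable $J$ this follows from Siu's analyticity theorem \cite{Siu}. Elkhadhra \cite{E} asked for an almost complex version of that theorem; for dimension four see also \cite{TWZZ}.

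The main tool is a function $v\geq1$ with logarithmic poles on $E$. We build it following the integrable theory: we take a potential of $T$ as in Skoda \cite{Sk} and attenuate its singularities by Kiselman's Legendre transform \cite{Ki}. The function $-v$ need not be plurisubharmonic. However each dyadic scale contributes a bounded error, and the integrality of densities bounds the number of scales involved by $Cv$. Hence $v$ satisfies a \textit{linear} elliptic inequality on every $J$-cycle. A weak Harnack inequality then takes the place of the usual unique continuation arguments.

Section \ref{forms} contains the local model and the basic facts on densities. Theorems \ref{thm:levels} and \ref{thm:main} are proved in section \ref{proof}. The examples and the proof of corollary \ref{cor:maps} are in section \ref{ex}.

\section{Lipschitz structures, two-forms and densities}
\label{forms}

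\subsection{From a semi-calibration to $J$}

Corollary \ref{cor:semi} follows from theorem \ref{thm:main} and the next proposition, a Lipschitz variant of the main observation in \cite{B2}.

\begin{Prop}
\label{Prop:semi}
Let $\beta$ be as in corollary \ref{cor:semi}. Near any point there are Lipschitz $H$ and $J$ such that every plane calibrated by $\beta^p/p!$ is a positively oriented $J$-invariant subspace of $H$.
\end{Prop}

\begin{proof}[\bf proof of proposition \ref{Prop:semi}]
Write $\beta(e,e')=g(Ae,e')$, where $g$ is the given metric and $A$ is skew-symmetric of norm at most one. Choose $a\in(0,1)$ outside the spectrum of $-A^2$ at the given point. Nearby, let $H$ be the sum of the eigenspaces of $-A^2$ with eigenvalue greater than $a$, and let $J=A(-A^2)^{-1/2}$ on $H$. Both are Lipschitz, by the holomorphic functional calculus. The restriction of $\beta$ to a calibrated plane has comass at most one and Pfaffian one. So the plane has a positive orthonormal basis $e_1,e_1',\dots,e_p,e_p'$ with $\beta(e_j,e_j')=1$. This forces $Ae_j=e_j'$ and $Ae_j'=-e_j$, whence $e_j\in H$ and $Je_j=e_j'$.
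\end{proof}

\subsection{From $J$ to a local model}

Theorems \ref{thm:main} and \ref{thm:levels} are local. Replacing $\M$ by $\M\times\R$ if necessary, assume $\dim\M=2n$. Complete a local Lipschitz unitary frame of $H$ to an orthonormal frame, and extend $J$ to $T\M$ by pairing the added vectors. After a linear change of coordinates and a dilation, we are in the ball $B_{10}\subset\C^n$, the cycles have finite mass, and the frame gives real linear isometries $\Phi(x):(\R^{2n},g_x)\to\C^n$ with
\be
\label{eq:model}
\Phi(x)J(x)=i\,\Phi(x),\qquad\Phi(0)=Id,\qquad\Lip\Phi\leq\eta,
\ee
where $\eta=\eta(n)$ is small. We work in this model until the end of section \ref{proof}. Balls are Euclidean. Constants $C$ may depend on the cycles.

Let $\om_0$ be the standard K\"ahler form and $\om=g(J\cdot,\cdot)$. We write $d^cf=-df\circ J$, and $d^c_0$ for the same operator in the standard structure. Thus $df+i\,d^cf$ is $J$-linear. On $\C^n\setminus\{0\}$ set
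$$u=\log|z|,\qquad\theta=d_0^cu,\qquad\kappa=d\theta .$$
We will use the identities
\be
\label{eq:kappa}
2\om_0=d(|z|^2\theta)=|z|^2(\kappa+2\,du\wedge\theta),\qquad
\kappa=\sum_{j=1}^{n-1}i\,a_j\wedge\bar a_j .
\ee
Here, at each point $z$, the $a_j$ are complex linear forms of norm $1/|z|$. The same is true of $a_0=du+i\theta$, and $2\,du\wedge\theta=i\,a_0\wedge\bar a_0$.

The following remark, that positivity fails only to second order, is the reason why Lipschitz regularity suffices.

\begin{lem}
\label{lem:alg}
Let $W$ be a Hermitian space of complex dimension $k$, and let $b_1,\dots,b_k:W\to\C$ be real linear. Suppose that the complex linear and antilinear parts of $b_j$ satisfy $|b_j'|\leq M_j$ and $|b_j''|\leq\delta M_j$, with $\delta\leq1$. Then, on the positive unit $2k$-vector of $W$,
$$\bigwedge_{j=1}^k i\,b_j\wedge\bar b_j\;\geq\;-C_k\,\delta^2M_1^2\cdots M_k^2 .$$
\end{lem}

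\begin{proof}
Expand the product. The term containing no factor $b_j''$ or $\overline{b_j''}$ is non-negative. The terms with exactly one such factor have type $(k\mp1,k\pm1)$, so they vanish on $W$. All other terms have at least two such factors.
\end{proof}

\subsection{Densities and blow-ups}

We quote two classical results. A closed, positive, integer multiplicity rectifiable current of bidimension $(p,p)$ in $\C^n$ is a \textit{positive holomorphic chain}, that is, a locally finite sum of $p$-dimensional analytic subvarieties with positive integer coefficients \cite{K}. The density of such a chain at any point is its algebraic multiplicity, hence an integer \cite{Th}.

Let $T$ be a $J$-cycle of dimension $2p$. For $x\in B_3$ and $0<r\leq3$, let $T_{x,r}$ be the push-forward of $T$ by $y\mapsto\Phi(x)(y-x)/r$, and set
$$\Theta_T(x,r)=\pi^{-p}\,(T_{x,r}\res B_1)(\om_0^p).$$
We use the same notation, with $\Phi=Id$, for holomorphic chains. The next lemma is standard for smooth $J$.

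\begin{lem}
\label{lem:dens}
(i) For $s\leq r$ we have $\Theta_T(x,s)\leq(1+Cr^2)\Theta_T(x,r)$. The density $\Theta_T(x)=\lim_{r\to0}\Theta_T(x,r)$ is upper semicontinuous. Moreover $\|T\|(B_r(x))\leq Cr^{2p}$, and $\|T\|(B_r(x))\geq r^{2p}/C$ if $x\in\spt T$.

(ii) If $x_j\in B_2$ and $r_j\to0$, a subsequence of $T_{x_j,r_j}$ converges to a positive holomorphic chain, possibly zero. The mass measures and the supports converge locally as well. In particular $\Theta_T$ is integer valued.
\end{lem}

\begin{proof}
By (\ref{eq:model}), the antilinear part of $\Phi(x)$ with respect to $J(y)$ is at most $C\eta|y-x|$. So $\Theta_T(x,r)$ is the normalized mass of $T_{x,r}$ in $B_1$, up to a factor $1+O(\eta r)$. By (\ref{eq:kappa}), the forms $\theta\wedge\kappa^{p-1}$ and $s^{-2p}|z|^2\theta\wedge(2\om_0)^{p-1}$ have the same restriction to $\p B_s$. Slicing and Stokes' theorem then give Lelong's identity
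$$\Theta_T(x,r)-\Theta_T(x,s)=(2\pi)^{-p}\big(T_{x,r}\res(B_1\setminus B_{s/r})\big)(\kappa^p)$$
for almost all radii, and for all radii by left continuity. For $s\geq r/2$, lemma \ref{lem:alg} bounds the right side below by $-Cr^2\Theta_T(x,r)$. Iterating, we obtain the first inequality. The existence of the limit, its semicontinuity and the upper mass bound follow. The density equals the multiplicity $\|T\|$-almost everywhere. It is therefore at least one on $\spt T$, which gives the lower bound.

In (ii) the Federer--Fleming theorem gives a limit integral cycle. The tangent planes of $T_{x_j,r_j}$ are locally $O(r_j)$-close to positive complex planes. Hence the limit is positive of bidimension $(p,p)$, and the masses converge because they are computed by $\om_0^p/p!$ up to a factor $1+o(1)$. The lower mass bound gives the convergence of the supports. Now apply the two quoted results.
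\end{proof}

The next lemma is of Allard type. Since $g$ is only Lipschitz, we include a proof.

\begin{lem}
\label{lem:one}
Points with $\Theta_T=1$ are regular. The regular part of $T$ is $C^{1,\gamma}$ for all $\gamma<1$, and it is smooth if $\Phi$ is smooth.
\end{lem}

\begin{proof}
We may assume that the point is $0$. By lemma \ref{lem:dens}(i), $\Theta_T(x,r)\to1$ as $(x,r)\to(0,0)$ with $x\in\spt T$. Every corresponding limit of $T_{x,r}$ is a holomorphic chain whose density ratios at the origin all equal one. It is therefore a complex $p$-plane through the origin, with multiplicity one. Say that $T_{0,r_j}\to P=\C^p\times\{0\}$, and write $z=(z',z'')$ accordingly. We claim that $P$ is the only limit.

Consider the matrix of forms
$$\Lambda=\big(h_1(|z'|^2)\,h_2(z'')\,z_l\,\bar z_k\,d\mathrm{vol}(z')\big)_{k\leq p<l}.$$
Here $h_1\in C_c^\infty([0,1))$ and $h_2\in C_c^\infty(\{|z''|<3\})$, with $h_2=1$ for $|z''|\leq2$. We normalize $h_1$ so that the integral of $\Lambda$ over the graph of a complex linear map $L$ with $|L|\leq1$ is $L$. Let $Z$ be the radial vector field and $Z^{0,1}$ its $(0,1)$ part. In $\{|z''|<2\}$ the form $\Lambda$ is $\bar\p$-closed and invariant under $z\mapsto e^{is}z$. There its Lie derivative along $Z$ equals $2d\iota_{Z^{0,1}}\Lambda+2\iota_{Z^{0,1}}d\Lambda$, and the last term has type $(p+1,p-1)$. Since $T_{x,r}$ is a cycle with tangent planes $O(r)$-close to complex ones,
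\be
\label{eq:slope}
|\p_r\,T_{x,r}(\Lambda)|\leq C\qquad\text{if }\ \spt T_{x,r}\cap\spt\Lambda\subset\{|z''|<2\}.
\ee

Suppose that $T_{x_j,s_j}\to P'\neq P$, with $x_j\in\spt T$. Passing to a subsequence of $(x_j,s_j)$, we arrange $|x_j|+s_j=o(r_j)$, so that $T_{x_j,r_j}\to P$. Fix a metric for weak convergence. Take $\delta$ smaller than the distance from $P$ to $P'$, and so small that the complex planes within $\delta$ of $P$ are graphs with $|L|\leq1$. Let $t_j\in(s_j,r_j)$ be the largest radius at which $T_{x_j,t_j}$ has distance $\delta$ from $P$. By the convergence of supports, (\ref{eq:slope}) applies on $[t_j,r_j]$ for large $j$. Thus $T_{x_j,t_j}(\Lambda)\to0$. A limit of $T_{x_j,t_j}$ is then a graph with $L=0$ at distance $\delta$ from $P$, which is absurd. This proves the claim.

Taking $r=|y-x|$, we see that the secants through $x,y\in\spt T$ approach $P$ as $x,y\to0$. So near $0$ the support is contained in a Lipschitz graph over $P$. It is the whole graph, by the constancy theorem applied to the projection of $T$. Nearby points of the support also have density one. The graph is thus strictly differentiable at each of its points, hence $C^1$.

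Finally, normalize at a regular point so that $\Phi=Id$ and the tangent plane is $P$. The graphing function solves $\bar\p h=R(z',h,Dh)$, where $R$ is as regular as $\Phi$ and its Lipschitz constant in the last variable tends to zero at the point. Difference quotients and the Calder\'on--Zygmund estimate $\|D\varphi\|_{L^l}\leq C_l\|\bar\p\varphi\|_{L^l}$, for $\varphi$ with compact support, give $h\in W^{2,l}_{loc}$ for all $l<\infty$. For smooth $\Phi$, the usual bootstrap gives $h\in C^\infty$.
\end{proof}

\section{Proof of theorem \ref{thm:main}}
\label{proof}

\subsection{A potential for the set of high density}

A smooth function $f\geq1$ and a smooth one-form $\xi$, on an open subset of $B_2$, form a \textbf{$K$-admissible pair} if
\be
\label{eq:adm}
|\xi+d^cf|\leq Kf,\qquad d\xi(e,Je)\geq-Kf\quad\text{for every unit vector }e.
\ee
For $K=0$ this would say that $-f$ is plurisubharmonic.

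\begin{Prop}
\label{Prop:pot}
Let $T$ be a $J$-cycle of dimension $2p$, $Q\geq1$ an integer and $E=\{x\in B_2:\Theta_T(x)\geq Q\}$. There are a constant $K$ and $K$-admissible pairs $(f_k,\xi_k)$ on $B_2$, for $k\geq2$, with the following properties. The $f_k$ increase to a function $v$ which is finite outside $E$, we have $f_k\leq2k$ everywhere and $f_k\geq k$ on $E$, and
\be
\label{eq:pole}
v(x)\geq\tfrac12\log\frac1{|x-x_0|}-K\qquad\text{for }x\in B_2,\ x_0\in E.
\ee
\end{Prop}

\begin{proof}[\bf proof of proposition \ref{Prop:pot}]
\textit{Step 1: integration along $T$}. Let $\varrho$ be a mollifier supported in $B_1$. For $x\in B_2$ and $0<\rho:=|y-x|<3$ set
$$\zeta(x,y)=\Big(\int\Phi(x+\rho z)\varrho(z)\,dz\Big)(y-x).$$
This map is smooth, $\rho/2\leq|\zeta|\leq2\rho$, and by (\ref{eq:model})
\be
\label{eq:zeta}
\begin{gathered}
|\zeta-\Phi(x)(y-x)|\leq C\rho^2,\\
|D\zeta(e,e')-\Phi(y)e'+\Phi(x)e|\leq C\rho\,(|e|+|e'|).
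\end{gathered}
\ee
So the antilinear part of $D\zeta$ for the structure $J(x)\oplus J(y)$ is $O(\rho)$. We keep the names $u,\theta,\kappa,a_j$ for the pull-backs by $\zeta$. Then
\be
\label{eq:aj}
|a_j'|\leq C/\rho,\qquad|a_j''|\leq C\qquad(0\leq j\leq n-1).
\ee

Let $\Psi$ be a smooth $(2p+l)$-form in $(x,y)$ whose support, locally in $x$, is compact in $\{0<\rho<3\}$. Define a smooth $l$-form in $x$ by
$$\fib{\Psi}(e_1,\dots,e_l)=(2\pi)^{-p}\int\Psi_{(x,y)}\big(e_1\wedge\dots\wedge e_l\wedge\vec T(y)\big)\,d\|T\|(y).$$
Since $\p T=0$, we have $d\fib{\Psi}=\fib{d\Psi}$, and $\fib{d\Psi}=0$ if $\Psi$ has degree $2p-1$. The same holds with an additional parameter $t$ adjoined to $x$. By lemma \ref{lem:dens},
\be
\label{eq:scale}
\int_{\{s\leq\rho\leq r\}}\rho^{-2p}\,d\|T\|(y)\leq C\big(1+\log(r/s)\big).
\ee

\textit{Step 2: a smoothed density}. Fix a smooth non-decreasing $\chi$ with $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[0,\infty)$. For $t\geq0$ let
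$$N(x,t)=\fib{\chi'(u+t)\,du\wedge\theta\wedge\kappa^{p-1}}.$$
From $\fib{d(\chi'(u+t)\,\theta\wedge\kappa^{p-1})}=0$ we get
$$\fib{\chi''(u+t)\,du\wedge\theta\wedge\kappa^{p-1}}=-\fib{\chi'(u+t)\,\kappa^p}.$$
Hence the differential of $N$ in $(x,t)$ is
\be
\label{eq:dN}
dN=-\fib{\chi'(u+t)\,(du+dt)\wedge\kappa^p}.
\ee
On the support of $\chi'(u+t)$, $\rho$ is comparable to $e^{-t}$. By (\ref{eq:aj}), (\ref{eq:scale}) and lemma \ref{lem:alg} on the tangent planes of $T$,
\be
\label{eq:Nbounds}
|d_xN|\leq Ce^t,\qquad\p_tN\leq Ce^{-2t}.
\ee
So $\tilde N=N+Ae^{-t}$ satisfies $\p_t\tilde N<0$ if the constant $A$ is large. We will enlarge $A$ once more in step 4.\footnote{The correction plays the role of $A|z|$ in Chirka's plurisubharmonic function $\log|z|+A|z|$, see \cite{IR}.}

Suppose that $t_j\to\infty$ and $T_{x_j,e^{-t_j}}\to T_\infty$. By (\ref{eq:zeta}), in the rescaled variable the maps $e^{t_j}\zeta(x_j,\cdot)$ tend to the identity in $C^1_{loc}(\C^n\setminus\{0\})$. Passing to the limit and slicing $T_\infty$ by spheres, as in lemma \ref{lem:dens}, we find
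\be
\label{eq:Nlimit}
\tilde N(x_j,t_j+t)\longrightarrow\int_\R\chi'(s+t)\,\Theta_{T_\infty}(0,e^s)\,ds\qquad\text{for every }t\in\R.
\ee
With $x_j=x$, this shows that $\tilde N(x,t)$ decreases to $\Theta_T(x)$ as $t\to\infty$.

Put $c=Q-\frac12$. We claim that the intervals
\be
\label{eq:gap}
\{t\geq0:\ c\leq\tilde N(x,t)\leq c+\tfrac14\}
\ee
have length bounded independently of $x\in B_2$. Otherwise, for suitable $x_j$, they contain $[t_j-j,t_j+j]$. Along a subsequence (\ref{eq:Nlimit}) holds, and its right side lies in $[c,c+\frac14]$ for all $t$. Letting $t\to\infty$, we find that the integer $\Theta_{T_\infty}(0)$ lies in $[Q-\frac12,Q-\frac14]$, a contradiction.

\medskip

\textit{Step 3: the Legendre transform}. Take $A$ so large that $\tilde N(x,0)>c$ for all $x$. For $x\notin E$ we have $\Theta_T(x)\leq Q-1<c$. So there is a unique $\tau(x)>0$ with $\tilde N(x,\tau(x))=c$, and $\tau$ is smooth on the open set $B_2\setminus E$. Define
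$$v(x)=1+\sup_{t\geq0}\int_0^t\big(\tilde N(x,s)-c\big)\,ds .$$
On $E$ we have $v=\infty$. Outside $E$ the supremum is attained at $\tau(x)$, so $v$ is smooth, and the bound on the intervals (\ref{eq:gap}) gives
\be
\label{eq:tau}
1+\tau\leq Cv .
\ee
If $x_0\in E$, then $\tilde N(x,s)\geq Q-Ce^s|x-x_0|$ by (\ref{eq:Nbounds}). For $|x-x_0|<1$, the choice $t=-\log|x-x_0|$ proves (\ref{eq:pole}); otherwise (\ref{eq:pole}) is trivial.

On $B_2\setminus E$ set
$$G=\chi(u+\tau)-\chi(u),\qquad\xi=\fib{G\,\theta\wedge\kappa^p}.$$
Note that $0\leq G\leq1$, and that $G$ vanishes unless $e^{-\tau-1}/2\leq\rho\leq2$. Since $\tilde N(x,\tau)=c$, formula (\ref{eq:dN}) gives $dv=\int_0^\tau d_xN\,ds=-\fib{G\,du\wedge\kappa^p}$. Hence
$$-dv+i\xi=\fib{G\,a_0\wedge\kappa^p}.$$
If every $a_j$ is replaced by $a_j'$, the integrand has type $(p+1,p)$, and its contraction with $\vec T(y)$ is $J(x)$-linear. By (\ref{eq:aj}) the replacement changes the integrand by at most $C\rho^{-2p}$. By (\ref{eq:scale}), the antilinear part of $-dv+i\xi$ is therefore at most $C(1+\tau)$. Since $dv+i\,d^cv$ is $J$-linear, this means that
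\be
\label{eq:first}
|\xi+d^cv|\leq C(1+\tau).
\ee

\textit{Step 4: positivity}. Differentiating $N(x,\tau)+Ae^{-\tau}=c$ and using (\ref{eq:dN}), we get
$$\fib{\chi'(u+\tau)(du+d\tau)\wedge\kappa^p}=-Ae^{-\tau}d\tau .$$
Now compute $d\xi=\fib{dG\wedge\theta\wedge\kappa^p+G\kappa^{p+1}}$, adding and subtracting $d^c\tau$ from $\theta$. The result is
\be
\label{eq:dxi}
\begin{split}
d\xi={}&\fib{\chi'(u+\tau)\,(du+d\tau)\wedge(\theta+d^c\tau)\wedge\kappa^p}+Ae^{-\tau}d\tau\wedge d^c\tau\\
&+\fib{G\,\kappa^{p+1}}-\fib{\chi'(u)\,du\wedge\theta\wedge\kappa^p}.
\end{split}
\ee
Evaluate this on $(e,Je)$, with $e$ a unit vector, and let $b=|(d\tau+i\,d^c\tau)(e)|$. The integrands are then evaluated on the complex $(p+1)$-dimensional space $W=\mathrm{span}(e,Je)\oplus T_yT$, where lemma \ref{lem:alg} applies with $\delta=\rho/3$.

The first term involves the form $a_0+d\tau+i\,d^c\tau$. On $W$ its linear part is at most $C/\rho+b$, and its antilinear part is $a_0''$. The integrand is thus at least $-C(1+\rho^2b^2)\rho^{-2p}$, and it is supported where $\rho$ is comparable to $e^{-\tau}$. So the first term is at least $-C(1+e^{-2\tau}b^2)$. The second term equals $Ae^{-\tau}b^2$. In the third term the integrand is at least $-C\rho^2\rho^{-2p-2}$, so this term is at least $-C(1+\tau)$ by (\ref{eq:scale}). The fourth term is bounded. None of these constants depends on $A$. For $A$ large the second term absorbs the error containing $b$, and
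\be
\label{eq:second}
d\xi(e,Je)\geq-C(1+\tau).
\ee
By (\ref{eq:tau}), (\ref{eq:first}) and (\ref{eq:second}), the pair $(v,\xi)$ is $C$-admissible on $B_2\setminus E$.

\medskip

\textit{Step 5: truncation}. Let $F$ be smooth, concave and non-decreasing on $[0,\infty)$, with $F(s)=s$ for $s\leq1$ and $F$ constant for $s\geq2$. Set
$$f_k=kF(v/k),\qquad\xi_k=F'(v/k)\,\xi .$$
By (\ref{eq:pole}), near $E$ the function $f_k$ is constant and $\xi_k=0$. So both are smooth on $B_2$. Concavity gives $vF'(v/k)\leq f_k$. This shows that $f_k$ increases with $k$, and it gives the first inequality in (\ref{eq:adm}). Next,
$$d\xi_k=F'(v/k)\,d\xi+k^{-1}F''(v/k)\,dv\wedge\xi .$$
With $a=|(dv+i\,d^cv)(e)|$ we have $(dv\wedge\xi)(e,Je)\leq-a^2+Cva\leq Cv^2$. Moreover $F''(v/k)$ is non-positive, and it vanishes unless $k\leq v\leq2k$. So $d\xi_k(e,Je)\geq-Cf_k$. The remaining properties are clear.
\end{proof}

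\subsection{Admissible pairs on a $J$-cycle}
\label{harnack}

Let $S$ be a $J$-cycle of dimension $m=2q$. Let $\sigma=\|S\|$, and let $\nabla$ be the gradient along $S$, both for the metric $g$. Integrals and $L^l$ norms refer to $\sigma$ unless another measure is shown. Put $\lambda=m/(m-1)$ and $\Om=\om^{q-1}/(q-1)!$. In this subsection $(f,\xi)$ is a $K$-admissible pair on $B_2$. Constants depend on $S$ and $K$, but not on the pair.

Let $|\xi|_S$ be the norm of the restriction of $\xi$ to the tangent plane, so that $|\xi|_S\leq|\nabla f|+Kf$. For a Lipschitz $(m-2)$-form $\Psi$ and $\varphi\in C_c^\infty(B_2)$, we can mollify $\Psi$ and use $\p S=0$ to obtain
\be
\label{eq:parts}
|S(\varphi\,d\xi\wedge\Psi)-S(\xi\wedge d\varphi\wedge\Psi)|\leq C\Lip(\Psi)\int|\varphi|\,|\xi|_S .
\ee
Let $e_1,\dots,e_q$ be a unitary basis of the tangent plane, and define the non-negative measure
$$\mu=\Big(\sum_{j=1}^qd\xi(e_j,Je_j)+qKf\Big)\sigma .$$
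On $\vec S$, the form $d\xi\wedge\Om$ equals $\sum_jd\xi(e_j,Je_j)$, and $d\varphi\wedge d^cf\wedge\Om$ equals $\nabla\varphi\cdot\nabla f$. So (\ref{eq:parts}) with $\Psi=\Om$, together with (\ref{eq:adm}), gives
\be
\label{eq:basic}
\Big|\int\varphi\,d\mu-\int\nabla\varphi\cdot\nabla f\Big|\leq C\int\big(f|\nabla\varphi|+|\varphi|f+|\varphi||\nabla f|\big).
\ee
Take $\varphi=\psi^2f^{\gamma-1}$ with $0\leq\gamma<1$. Since $\mu\geq0$, Young's inequality yields
\be
\label{eq:cacc}
\int\psi^2f^{\gamma-2}|\nabla f|^2\leq C_\gamma\int(\psi^2+|\nabla\psi|^2)f^\gamma\qquad\text{for }\psi\in C_c^\infty(B_2).
\ee

We also need a Sobolev inequality. Let $R$ be a restriction of $S$ which is an integral current with compact support. The isoperimetric inequality \cite[4.2.10]{F} gives $R'$ with compact support, $\p R'=\p R$ and $\mathbf{M}(R')\leq C\,\mathbf{M}(\p R)^\lambda$. Since $\om_0^q$ is exact,
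\be
\label{eq:iso}
\mathbf{M}(R)\leq CR(\om_0^q)=CR'(\om_0^q)\leq C\,\mathbf{M}(\p R)^\lambda .
\ee
Apply this to the superlevel sets of $\varphi^2$ and use the coarea formula for slices \cite[\S28]{Si}. For $\varphi\in C_c^\infty(B_2)$ and any $r>0$ we obtain
\be
\label{eq:sob}
\|\varphi^2\|_{L^\lambda}\leq C\int|\nabla\varphi^2|\leq C\int\big(r^{-1}\varphi^2+r|\nabla\varphi|^2\big).
\ee
For concentric balls $B_r\subset B_{2r}$ contained in $B_2$ and $0<\gamma<1$, inequalities (\ref{eq:cacc}) and (\ref{eq:sob}) give
\be
\label{eq:rev}
\Big(r^{-m}\int_{B_r}f^{\gamma\lambda}\Big)^{1/\lambda}+r^{2-m}\int_{B_r}f^{\gamma-2}|\nabla f|^2\leq C_\gamma\,r^{-m}\int_{B_{2r}}f^\gamma .
\ee
Choose $\gamma=2/(1+\lambda)$, so that $\gamma\lambda=2-\gamma$. By Cauchy--Schwarz, then by H\"older's inequality and $\sigma(B_{2r})\leq Cr^m$,
\be
\label{eq:grad}
r^{1-m}\int_{B_r}|\nabla f|\leq C\Big(r^{-m}\int_{B_{2r}}f^\gamma\Big)^{1/\gamma}\leq Cr^{-m}\int_{B_{2r}}f .
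\ee

The next statement is a weak Harnack inequality. No Poincar\'e inequality is available on $S$, so we use the variant of Moser's argument which iterates on powers of $\log f$, as in \cite[Chapter 4]{HL}.

\begin{Prop}
\label{Prop:harnack}
There is $\varepsilon_0>0$ with the following property. If $\sigma(B_1\cap\{f>M\})\leq\varepsilon_0$ for some $M\geq1$, then $\int_{B_R}f\leq C$, where $R\in(0,1)$ and $C$ depend only on $S$, $K$ and $M$.
\end{Prop}

\begin{proof}[\bf proof of proposition \ref{Prop:harnack}]
Let $w=1+\log f\geq1$. For $\gamma=0$, (\ref{eq:cacc}) reads
\be
\label{eq:hardy}
\int\varphi^2|\nabla w|^2\leq C_0\int(\varphi^2+|\nabla\varphi|^2).
\ee
In particular $\int_{B_1}|\nabla w|^2\leq C$.

\textit{Step 1}. Let $P(t)$ be the mass in $B_1$ of $\p(S\res\{w>t\})$, so that $\int P(t)\,dt\leq C$. For $t>1+\log M$ with $P(t)<\infty$, set $a(r)=\sigma(B_r\cap\{w>t\})$. By slicing and (\ref{eq:iso}),
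$$a(r)^{1/\lambda}\leq C_1\big(P(t)+a'(r)\big)\qquad\text{for a.e. }r<1 .$$
If $a(1/2)^{1/\lambda}>2C_1P(t)$, then $(a^{1/m})'\geq1/(2mC_1)$ almost everywhere on $(1/2,1)$, and so $a(1)\geq(4mC_1)^{-m}$. We choose $\varepsilon_0<1$ small enough to exclude this. Hence $a(1/2)\leq a(1/2)^{1/\lambda}\leq2C_1P(t)$. Integrating in $t$, we get $\int_{B_{1/2}}w\leq C$.

\textit{Step 2}. For $b\geq1/2$, distinguishing whether or not $w\geq2\sqrt{C_0}\,b$, we have
$$2b^2w^{2b-2}\leq\frac{w^{2b}}{2C_0}+(Cb)^{2b}.$$
Let $\varphi=\psi w^b$, where $0\leq\psi\leq1$ is supported in $B_{1/2}$. By (\ref{eq:hardy}),
$$\int|\nabla\varphi|^2\leq2\int|\nabla\psi|^2w^{2b}+\frac12\int(\varphi^2+|\nabla\varphi|^2)+(Cb)^{2b}.$$
Absorb the gradient term and apply (\ref{eq:sob}) with $r=1$. Take $2b=\lambda^j$, and let $A_j$ be the $L^{\lambda^j}$ norm of $w$ on the ball of radius $\frac14+2^{-j-2}$. We find
$$A_{j+1}\leq(C4^j)^{\lambda^{-j}}(A_j+C\lambda^j).$$
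The product of the factors $(C4^j)^{\lambda^{-j}}$ converges, and $A_0\leq C$ by step 1. Therefore $A_j\leq C\lambda^j$, and $\|w\|_{L^l(B_{1/4})}\leq Cl$ for every $l\geq1$. Summing the exponential series, we get $\int_{B_{1/4}}f^{\gamma_0}\leq C$ for some $\gamma_0>0$. Finitely many applications of (\ref{eq:rev}) raise the exponent to at least one.
\end{proof}

\subsection{Counting the poles}

We now show that a logarithmic pole carries a definite amount of the measure $\mu$ at every small scale. The argument is a perturbation of the Lelong--Jensen formula.

\begin{Prop}
\label{Prop:count}
Let $E$ and $(f_k,\xi_k)$ be as in proposition \ref{Prop:pot}, and let $\mu_k$ be the associated measures on $S$. Assume that $\sup_k\int_{B_R}f_k<\infty$ for some $R\in(0,1)$. Then there are $c_1,r_1>0$ such that
$$\liminf_{k\to\infty}\mu_k(B_r(x_0))\geq c_1r^{m-2}\qquad\text{for }x_0\in E\cap\spt S\cap B_{R/2},\ r\leq r_1 .$$
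\end{Prop}

\begin{proof}[\bf proof of proposition \ref{Prop:count}]
Use the coordinates $z=\Phi(x_0)(y-x_0)$. In them $\Phi=Id+O(|z|)$, and the estimates of subsection \ref{harnack} hold with constants independent of $x_0$. We drop the index $k$ and take $r\leq R/25$.

Fix a smooth non-increasing $\varphi$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$, and let $\varphi_r=\varphi(|z|/r)$. With $\Om_0=\om_0^{q-1}/(q-1)!$, define
\begin{gather*}
\nu(r)=r^{2-m}S(\varphi_r\,d\xi\wedge\Om_0),\qquad I(r)=r^{-m}S(f\varphi_r\,\om_0^q/q!),\\
D(r)=r^{-m}\int_{B_{2r}}f .
\end{gather*}
Note that $D(r)\leq CI(4r)$. By (\ref{eq:parts}) and (\ref{eq:grad}), if $\Psi$ has compact support in $B_r$ and $\Lip\Psi\leq Cr^{2-m}$, then
\be
\label{eq:err}
|S(d\xi\wedge\Psi)|\leq CrD(r).
\ee
Taking $\Psi=r^{2-m}\varphi_r(\Om-\Om_0)$, we obtain
\be
\label{eq:numu}
\Big|\nu(r)-r^{2-m}\int\varphi_r\,d\mu\Big|\leq CrD(r).
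\ee

\textit{Step 1: two differential inequalities}. Let $Z$ be the radial field. Cartan's formula and (\ref{eq:kappa}) give, for $l\geq0$,
\be
\label{eq:cartan}
\begin{gathered}
r\p_r\big(r^{-2l}\varphi_r\,\om_0^l\big)=-d\big(r^{-2l}\varphi_r\,\iota_Z\om_0^l\big)+P_l,\\
P_l=-(Z\varphi_r)\Big(\frac{|z|^2}{2r^2}\Big)^l\kappa^l .
\end{gathered}
\ee
Let $P_l^J$ be obtained from $P_l$ by pulling back, at each point, by the linear map $\Phi$. It is a non-negative combination of products of forms $i\,a\wedge\bar a$ with $a$ $J$-linear, and it has size $O(r^{-2l})$. The difference $P_l-P_l^J$ has size $O(r^{1-2l})$ and Lipschitz constant $O(r^{-2l})$.

Take $l=q-1$. The exact term in (\ref{eq:cartan}) does not contribute to $\nu'$. By (\ref{eq:adm}) we have $S(d\xi\wedge P_{q-1}^J)\geq-Cr^2D(r)$, and (\ref{eq:err}) applies to $P_{q-1}-P^J_{q-1}$. Thus
\be
\label{eq:nu}
\nu'(r)\geq-CD(r).
\ee

Take $l=q$, and let $\psi_r(z)=\int_{|z|/r}^\infty s\varphi(s)\,ds$. Then $0\leq\psi_r\leq\varphi_r$ and $\varphi_r\,\iota_Z\om_0=-r^2d_0^c\psi_r$. Using $\p S=0$, and then (\ref{eq:grad}), we get
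\begin{align*}
rI'(r)&=-r^{2-m}S(df\wedge d_0^c\psi_r\wedge\Om_0)+S(fP_q)/q!\\
&\geq-r^{2-m}\int\nabla f\cdot\nabla\psi_r-CrD(r).
\end{align*}
By (\ref{eq:basic}) and (\ref{eq:grad}), the last integral may be replaced by $\int\psi_r\,d\mu$, which is at most $\int\varphi_r\,d\mu$. With (\ref{eq:numu}) this gives
\be
\label{eq:I}
I'(r)\geq-\frac{\nu(r)}r-CD(r).
\ee

\textit{Step 2: integration}. For $r_0\leq R/100$ let $Y=\sup_{r\leq4r_0}I(r)/|\log r|$. This is finite because $f$ is smooth, and $D(r)\leq CY|\log r|$ for $r\leq r_0$. Integrating first (\ref{eq:nu}) and then (\ref{eq:I}), we find for $s\leq r\leq r_0$
\be
\label{eq:jensen}
I(s)\leq I(r)+\nu(r)\log\frac rs+CYr|\log r|\Big(1+\log\frac rs\Big),
\ee
with $C$ independent of $r_0$. By the hypothesis and (\ref{eq:basic}), (\ref{eq:grad}), (\ref{eq:numu}), both $I$ and $|\nu|$ are at most $C(r_0)$ on $[r_0,4r_0]$. Taking $r=r_0$ in (\ref{eq:jensen}), we get $Y\leq C(r_0)+CYr_0|\log r_0|$. We fix $r_0$ so small that the last term can be absorbed. Then $Y$ is bounded independently of $k$ and $x_0$.

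Now restore the index $k$. By (\ref{eq:pole}), monotone convergence and the lower mass bound for $S$,
$$\lim_{k\to\infty}I_k(s)\geq c_0|\log s|-C$$
for some $c_0>0$ independent of $x_0$. In (\ref{eq:jensen}) let first $k\to\infty$ and then $s\to0$. We obtain $\liminf_k\nu_k(r)\geq c_0-Cr|\log r|$. For small $r$, (\ref{eq:numu}) turns this into the claimed bound.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[\bf proof of theorem \ref{thm:levels}]
Let $(f_k,\xi_k)$ be given by proposition \ref{Prop:pot}. The smooth functions $h_k=\log f_k/\log k$ are uniformly bounded and tend pointwise to the indicator function of $E$. By (\ref{eq:cacc}) with $\gamma=0$, $\nabla h_k\to0$ in $L^2_{loc}(\sigma)$. So for every test form $\Psi$
$$(S\res E)(d\Psi)=\lim_kS(h_k\,d\Psi)=-\lim_kS(dh_k\wedge\Psi)=0 .$$

Assume now that $\sigma(E)=0$. Then $v<\infty$ almost everywhere, so $\sigma(B_1\cap\{v>M\})\leq\varepsilon_0$ for some $M$. Since $f_k\leq v$, proposition \ref{Prop:harnack} bounds $\int_{B_R}f_k$ uniformly in $k$. By (\ref{eq:basic}) and (\ref{eq:grad}), also $\mu_k(B_{3R/4})\leq C$.

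Let $x_1,\dots,x_L\in E\cap\spt S\cap B_{R/2}$ be $2r$-separated, with $r\leq\min(r_1,R/4)$. The balls $B_r(x_j)$ are disjoint, so proposition \ref{Prop:count} gives
$$L\,c_1r^{m-2}\leq\liminf_k\mu_k(B_{3R/4})\leq C .$$
This is the required bound near the center of the local model, which is an arbitrary point of $\M$.
\end{proof}

\begin{proof}[\bf proof of theorem \ref{thm:main}]
By theorem \ref{thm:levels} with $S=T$, every $T\res\{\Theta_T\geq Q\}$ is a cycle. Hence so is the locally finite sum
$$T'=\sum_{Q\geq1}\frac1Q\,T\res\{\Theta_T=Q\}.$$
Since $\Theta_T$ is almost everywhere the multiplicity of $T$, the current $T'$ is a $J$-cycle of multiplicity one, with the same support as $T$. The set $E'=\{\Theta_{T'}\geq2\}$ is therefore $\|T'\|$-negligible. By theorem \ref{thm:levels}, with both cycles equal to $T'$, it has locally finite $(2p-2)$-content. By lemmas \ref{lem:dens} and \ref{lem:one}, $\Sing T=\Sing T'\subset E'$.

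The statement on the regular part is contained in lemma \ref{lem:one}, because $g$ and $\Phi$ can be chosen smooth when $H$ and $J$ are.
\end{proof}

\section{Final remarks}
\label{ex}

\textbf{Examples}. The following examples show the limits of theorem \ref{thm:main}.

\medskip

$\bullet$ The variety $\{z_1z_2=0\}\subset\C^{p+1}$ shows that the exponent $2p-2$ is optimal. The size of the singular set is not controlled by the mass: consider the curves $\{z_2(z_2-\varepsilon P(z_1))=0\}$ in the unit bidisc, where the polynomial $P$ has many zeros near the origin and $\varepsilon$ is small.

\medskip

$\bullet$ H\"older continuity of $J$ is not enough. The failure of unique continuation for H\"older structures is known, see \cite{IPR}; here is a version in the setting of \cite{B1}. On $\R^5$ take $\alpha=dt-y_1dx_1-y_2dx_2$. Let $\Gamma\subset\R$ be a Cantor set of positive length. Let $\delta:\R\to[0,1]$ be smooth, with bounded derivatives, and vanish exactly on $\Gamma$. The function $f=e^{-1/\delta}$, extended by zero, is smooth, and $|f^{(j)}|\leq C_jf\delta^{-2j}$. Choose $\chi\in C_c^\infty((0,2))$ with $\chi(1)=1$, and put
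$$b(x_1,t)=f''(x_1)\,\chi\big(t/f(x_1)\big),\qquad b=0\ \text{ for }x_1\in\Gamma .$$
For $x_1\notin\Gamma$ we have $|b|\leq Cf\delta^{-4}$ and $|Db|\leq C\delta^{-4}$. Hence $|b|^{1/\gamma}\,\mathrm{sign}\,b$ is Lipschitz for every $\gamma\in(0,1)$, and so $b\in C^{0,\gamma}$.

The fields
$$X_1=\p_{x_1}+y_1\p_t+b\,\p_{y_1},\qquad\p_{y_1},\qquad X_2=\p_{x_2}+y_2\p_t,\qquad\p_{y_2}$$
form a symplectic frame of $(\ker\alpha,d\alpha)$. Define $J$ by $JX_1=X_2$, $J\p_{y_2}=\p_{y_1}$ and $J^2=-Id$. Then $d\alpha(v,Jv)=0$ for all $v\in\ker\alpha$, and $J\in C^{0,\gamma}$ for all $\gamma<1$. The two smooth Legendrians
$$\{y_1=y_2=t=0\},\qquad\{y_1=f'(x_1),\ y_2=0,\ t=f(x_1)\}$$
both have tangent plane $X_1\wedge X_2$, so their sum is a $J$-cycle. They meet exactly over $\{x_1\in\Gamma\}$, which has empty interior. The singular set is therefore a copy of $\Gamma\times\R$, and it has positive $\mathcal{H}^2$-measure.

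\medskip

\textbf{Pseudoholomorphic maps}. For $U$ as in corollary \ref{cor:maps}, we use three facts from the preprint \cite{Ca}. The hyperplanes $\Pi\subset\CP^N$ carry their invariant probability measure.
\begin{itemize}
\item[(a)] For almost every $\Pi$, integration over the preimage of $\Pi$ in the regular set of $U$ defines a $J$-cycle $T_\Pi$ of dimension $2n-2$ in $\M$.
\item[(b)] For almost every pair, $\spt T_\Pi\cap\spt T_{\Pi'}\subset\Sing(T_\Pi+T_{\Pi'})$.
\item[(c)] For each compact $K$ there is $\delta>0$ such that every $x\in K\cap\Sing U$ belongs to $\spt T_\Pi$ with probability at least $\delta$.
\end{itemize}
The averaging argument below is also adapted from \cite{Ca}.

\begin{proof}[\bf proof of corollary \ref{cor:maps}]
If the statement fails, there are a compact $K$ and finite $r_j$-separated sets $F_j\subset K\cap\Sing U$ with $r_j^{2n-4}\,\#F_j\to\infty$. Consider the proportion of points of $F_j$ which lie in $\spt T_\Pi\cap\spt T_{\Pi'}$. By (a), (b) and theorem \ref{thm:main}, it tends to zero for almost every pair. By (c), its mean is at least $\delta^2$. This contradicts dominated convergence.
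\end{proof}

\textbf{What remains open?} Our proof relies on the complex orientation of the tangent planes. It says nothing about cycles in which both orientations occur, or about semi-calibrations other than powers of a two-form. Theorem \ref{thm:levels} controls the size of the sets $\{\Theta_T\geq Q\}$, but we do not know whether they are locally finite unions of points and supports of $J$-cycles, as they are when $J$ is integrable.

\end{document}
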